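\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Hyperbolic 3-manifolds as higher expanders]{The smallest positive Hodge eigenvalue and the waist of hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed hyperbolic 3-manifold has a tower of finite covers for which the positive spectrum of the Laplacian on forms of all degrees is bounded away from zero. It also has a tower in which every map to the plane has a fiber of size proportional to the volume. In both cases the covers can be chosen to fiber over the circle. We further construct towers with a uniform gap which consist of rational homology spheres, or of mapping tori with first Betti number one. The estimate for maps to the plane rests on an isoperimetric inequality for integral cochains, valid for every finitely presented Kazhdan group.
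\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Hodge theory, the positive eigenvalues of the Laplacian on the differential forms of a closed oriented Riemannian 3-manifold $M$ fall into two families. The first consists of the positive eigenvalues on functions and begins with $\lambda_1(M)$. The second begins with
\[\lambda_1^*(M)=\inf_\omega\frac{\int_M|d\omega|^2}{\int_M|\omega|^2},\]
where $\omega$ runs through the nonzero coexact 1-forms. Thus
\[\lambda(M)=\min\{\lambda_1(M),\lambda_1^*(M)\}\]
is the smallest positive eigenvalue in any degree. All manifolds in this paper are orientable.

If $M$ is hyperbolic of Heegaard genus at most $g$, then inequalities of Buser \cite{Bu} and Lackenby \cite{La} give $\lambda_1(M)\le C(g)/\vol(M)$. For mapping tori of fixed fiber genus, Baik, Gekhtman and Hamenst\"adt \cite{BGH} found the optimal power of the volume in this estimate. They also showed that typical and random mapping tori have $\lambda_1$ of order $\vol(M)^{-2}$.

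The picture changes when the genus may grow. A \emph{tower} over $M$ is a sequence of connected finite covers $M\leftarrow M_1\leftarrow M_2\leftarrow\cdots$ whose degrees tend to infinity. Long, Lubotzky and Reid \cite{LLR} proved that every closed hyperbolic 3-manifold has a tower with $\inf_i\lambda_1(M_i)>0$. Such manifolds are expanders: a surface which halves the volume has area at least $c\vol(M_i)$. In particular, every generic map $M_i\to\R$ has a fiber of at least this area.

Our subject is expansion in the next dimension, where functions are replaced by 1-forms and the line by the plane. The standard source of expanders does not help with the first problem. Namely, the spectrum of $\mathbb H^3$ on coexact 1-forms is $[0,\infty)$, so $\lambda_1^*$ tends to zero along congruence covers whose injectivity radius tends to infinity. Hyperbolic rational homology spheres of unbounded volume with $\lambda_1^*$ bounded below were constructed by Abdurrahman, Adve, Giri, Lowe and Zung \cite{AAGLZ}. Lin and Lipnowski \cite{LL} found further families, including arithmetic ones. We know of no earlier sequence of hyperbolic 3-manifolds of unbounded volume with a uniform gap in both families of eigenvalues. Our first result provides one over every base.

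\begin{thm}\label{thm1}
Every closed hyperbolic 3-manifold has a tower $(M_i)$ with $\inf_i\lambda(M_i)>0$.
\end{thm}

The first Betti numbers in these towers are proportional to the volume. For suitable base manifolds, they can be made as small as possible.

\begin{thm}\label{thm2}
\begin{enumerate}
\item There is a closed hyperbolic 3-manifold $N$ with a tower of regular covers $N_i$ such that $b_1(N_i)=0$ for all $i$ and $\inf_i\lambda(N_i)>0$.
\item There is a hyperbolic mapping torus with a tower of regular covers $M_i$ such that $b_1(M_i)=1$ for all $i$ and $\inf_i\lambda(M_i)>0$.
\item The manifold $N$ has an infinite regular cover on which the Laplacian on $L^2$-forms is invertible in every degree.
\end{enumerate}
\end{thm}

Part (3) gives a negative answer to the zero-in-the-spectrum question \cite{Lo} within the class of complete hyperbolic 3-manifolds. The first counterexamples, of variable curvature, are due to Farber and Weinberger \cite{FW}, who also use surgery.

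The problem for maps to the plane goes back to Gromov's work on waists and topological overlap \cite{Gr}. Two-dimensional complexes of bounded degree with the overlap property were obtained from buildings \cite{KKL,EK}. Bader and Sauer \cite{BS} proved a linear waist inequality in codimension two for the finite covers of a closed manifold with Kazhdan fundamental group. This hypothesis fails for all hyperbolic 3-manifolds. To our knowledge, the best result in dimension three is due to Zung \cite{Z}. He constructs 3-manifolds of bounded geometry which expand in all degrees and have large fibers over $\R^2$, with losses which are polylogarithmic in the volume. We obtain the linear bound, and we obtain it over every hyperbolic base.

\begin{thm}\label{thm3}
Every closed hyperbolic 3-manifold has a tower $(M_i)$ for which there is a number $c>0$ with the following properties.
\begin{enumerate}
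\item Every continuous map $M_i\to\R^2$ has a fiber whose $1$-neighborhood has volume at least $c\vol(M_i)$.
\item Every map $M_i\to\R^2$ which is piecewise linear for some smooth triangulation has a fiber of length at least $c\vol(M_i)$.
\end{enumerate}
\end{thm}

Both estimates are sharp up to the constant. For (2), consider a generic map which is affine on the simplices of a triangulation lifted from the base.

We may apply Theorems \ref{thm1} and \ref{thm3} to a finite cover of the given manifold. Hence by Agol's theorem \cite{A}, all the $M_i$ can be taken to be mapping tori, with injectivity radius larger than any given number. The constants are not explicit, and the two theorems use different towers. The injectivity radius stays bounded in both, and we prove nothing about the waist of congruence covers.

The idea of transporting expansion from a complex to a 3-manifold by Dehn surgery is Zung's. Surgery which kills the homology of a cover appears in \cite{CL}, and the control of $\lambda_1^*$ through Lagrangian subspaces in \cite{AAGLZ}. The filling argument in Section \ref{plane} is Gromov's, in the form explained in \cite{DKW}. The main additional ingredients of Theorem \ref{thm3} are a twisted double of a link exterior, in which the relators of a Kazhdan group bound equivariantly, and Proposition \ref{small}. The latter is a version for the counting norm of the $\ell^1$-inequality of \cite{BS}.

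Section \ref{spectra} translates spectral gaps into homological terms, and Section \ref{covers} proves Theorem \ref{thm1}. In Section \ref{surgery} we attach a link exterior to a presentation of a Kazhdan group and study its fillings. This leads to Theorem \ref{thm2} in Section \ref{tori}. Section \ref{cochains} contains the isoperimetric inequality, from which Theorem \ref{thm3} is derived in Section \ref{plane}.

\section{Spectra of covers}\label{spectra}

Let $M$ be a closed Riemannian 3-manifold, let $\pi_1(M)\to G$ be an epimorphism, and let $M_G$ be the corresponding regular cover. A \emph{unitary module} is a complex Hilbert space $V$ with a unitary right action of $G$. For a finite cell structure on $M$, the complex
\[C_*(M;V)=V\otimes_{\Z G}C_*(M_G)\]
consists of finite powers of $V$ and bounded operators. If $V=\ell^2(H\backslash G)$, it is the $\ell^2$-chain complex of $H\backslash M_G$.

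Homology always means kernel modulo image, without taking closures. Thus $\partial_{k+1}$ has closed range if and only if $H_k$ is Hausdorff. This property is invariant under chain homotopy equivalences by bounded operators, so it does not depend on the cell structure. Recall also that an operator has closed range if and only if its adjoint does.

We use the de Rham theorem for manifolds of bounded geometry in the following form \cite{GKS}. See also \cite{GS}, and \cite{Ma} for finite covers.

\begin{theorem}\label{derham}
Let $\hat M$ be a countable disjoint union of covers of $M$, equipped with the lifts of the metric and of a smooth triangulation. Then the unreduced $L^2$ de Rham cohomology of $\hat M$ and its unreduced simplicial $\ell^2$-cohomology are isomorphic as topological vector spaces.
\end{theorem}

\begin{corollary}\label{gap}
\begin{enumerate}
\item Let $G_i<G$ be subgroups of finite index, and let $V=\bigoplus_i\ell^2(G_i\backslash G)$. If $\partial_1$ and $\partial_2$ have closed range in $C_*(M;V)$, then $\inf_i\lambda(G_i\backslash M_G)>0$.
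\item If $H_0(M;\ell^2G)=H_1(M;\ell^2G)=0$, then the Laplacian of $M_G$ is invertible in every degree.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem \ref{derham} to the disjoint union of the covers in (1). It shows that $d$ has closed range on functions and on 1-forms. This means that the positive spectrum of $d^*d$ is bounded away from zero in these two degrees, which is the claim.

In (2), the operators $\partial_1,\partial_2$ have closed range, and the adjoint complex is exact in degrees 0 and 1. Hence the $L^2$-cohomology of $M_G$ vanishes in these degrees and is Hausdorff in degree 2. So the Laplacian is invertible on functions and on 1-forms. The Hodge star gives the other two degrees.
\end{proof}

\section{Covers of a given manifold}\label{covers}

In this section we prove Theorem \ref{thm1}. The covers are obtained by cutting and regluing along two surfaces whose homology survives in the ambient manifold. We use real coefficients unless others are indicated.

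\begin{lemma}\label{surfaces}
Every closed hyperbolic 3-manifold has a finite cover $M$ which contains disjoint embedded closed connected orientable surfaces $\Sigma_1,\Sigma_2$ such that
\[H_j(\Sigma_1)\oplus H_j(\Sigma_2)\to H_j(M)\]
is injective for $j=1,2$.
\end{lemma}

\begin{proof}
By \cite{A}, after passing to a finite cover we may assume that the fundamental group $\Gamma$ is compact special. Then each quasiconvex subgroup of $\Gamma$ is separable and is a retract of a subgroup of finite index \cite{HW}.

By \cite{KM}, $\Gamma$ contains a quasi-Fuchsian closed surface group $\Gamma_1$. Choose a loxodromic element $\gamma\in\Gamma$ whose fixed points lie off the limit set of $\Gamma_1$. For large $n$, the Klein--Maskit combination theorem shows that $\Gamma_1$ and $\gamma^n\Gamma_1\gamma^{-n}$ generate a convex cocompact free product $\Gamma_0$. Moreover, $\Gamma_0\backslash\mathbb H^3$ contains disjoint embedded surfaces $\Sigma_1,\Sigma_2$ which carry the two factors.

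By separability, $\Sigma_1\cup\Sigma_2$ embeds in a finite cover whose group contains $\Gamma_0$ \cite{Sc}. Intersect this group with a subgroup of finite index which retracts onto $\Gamma_0$, and let $M$ be the resulting cover. The surfaces still embed, and the retraction shows that $H_*(\Gamma_0)\to H_*(M)$ is injective.
\end{proof}

Put $\Sigma=\Sigma_1\cup\Sigma_2$ and let $P$ be $M$ cut along $\Sigma$. Since the classes $[\Sigma_k]$ are independent, $P$ is connected. The two sides of $\Sigma$ give inclusions $\iota_\pm:\Sigma\to\partial P$.

\begin{lemma}\label{sides}
The maps $\iota_\pm:H_1(\Sigma)\to H_1(P)$ are injective and equal.
\end{lemma}

\begin{proof}
They are injective since $H_1(\Sigma)$ injects into $H_1(M)$. For the same reason, the kernel of $H_1(\partial P)\to H_1(P)$ is contained in the subspace $\{\iota_+x-\iota_-x\mid x\in H_1(\Sigma)\}$ of $H_1(\partial P)$. By Poincar\'e--Lefschetz duality, the kernel has half the dimension of $H_1(\partial P)$. So it equals this subspace.
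\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $G={\rm PSL}_2(\Z)$, generated by elements $t_1,t_2$ of orders 2 and 3, and let $G_i$ be the principal congruence subgroup of level $3^i$. By Selberg's theorem, the Cayley graphs of the groups $G/G_i$ are expanders (see \cite{Lu}). Define an epimorphism $\pi_1(M)\to G$ by recording $t_k^{\pm1}$ whenever a loop crosses $\Sigma_k$. Let $V=\bigoplus_i\ell^2(G_i\backslash G)$.

The covering is trivial over $P$. Therefore $C_*(M;V)$ is the mapping cone of
\[V\otimes C_*(\Sigma)\to V\otimes C_*(P),\qquad v\otimes x\mapsto vt_k\otimes\iota_+x-v\otimes\iota_-x\quad(x\in C_*(\Sigma_k)).\]
The finite dimensional real complexes $C_*(\Sigma)$ and $C_*(P)$ are homotopy equivalent to their homology. These equivalences remain bounded after tensoring with $V$. Hence $C_*(M;V)$ is homotopy equivalent to the cone of the maps
\[\theta_j:V\otimes H_j(\Sigma)\to V\otimes H_j(P)\]
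given by the same formula. By Corollary \ref{gap}, it suffices to show that $\theta_0$ and $\theta_1$ have closed range.

We have $\theta_0(v_1,v_2)=v_1(t_1-1)+v_2(t_2-1)$. So $\theta_0\theta_0^*$ is the direct sum of the Laplacians of the Cayley graphs, and its range is closed by expansion. By Lemma \ref{sides}, $\theta_1$ is the direct sum of the operators $t_k-1$ on $V\otimes H_1(\Sigma_k)$, followed by the closed embedding $1\otimes\iota_+$. Since $t_k$ is a unitary of finite order, $t_k-1$ has closed range. This proves the theorem.
\end{proof}

\section{Surgery on a presentation}\label{surgery}

The purpose of this section is to build a hyperbolic 3-manifold whose first homology vanishes for all unitary modules of a given Kazhdan group.

From now on we fix an infinite, residually finite group with property (T) and a finite presentation
\[\Lambda=\langle x_1,\dots,x_d\mid r_1,\dots,r_m\rangle.\]
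For example, $\Lambda={\rm SL}_3(\Z)$ will do. We also fix nested normal subgroups $\Lambda_i$ whose indices $n_i$ are finite and tend to infinity. Let $Y$ be the presentation complex and $\tilde Y$ its universal cover. For a unitary module $V$, the complex $C_*(Y;V)$ is
\[V^m\xrightarrow{\ \partial_2\ }V^d\xrightarrow{\ \partial_1\ }V.\]
Here $\partial_2v=vJ$, where $J=(\partial r_j/\partial x_k)$ is the matrix of Fox derivatives.

Property (T) implies that $H^1(\Lambda;V)=0$ for every unitary module \cite{BHV}. The following consequence is well known.

\begin{lemma}\label{kazhdan}
For every unitary module $V$, we have $\im\partial_2=\ker\partial_1$, and $\partial_1$ has closed range.
\end{lemma}

\begin{proof}
We claim that $\Delta_1=\partial_1^*\partial_1+\partial_2\partial_2^*$ is invertible. Otherwise there are unit vectors $u_k\in V^d$ with $\partial_1u_k\to0$ and $\partial_2^*u_k\to0$. In an ultrapower of $V$, they define a nonzero cocycle which is orthogonal to all coboundaries. This contradicts the vanishing of $H^1$.

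Write a given $u\in\ker\partial_1$ as $\Delta_1u'$. Then $\partial_1\partial_1^*\partial_1u'=0$, so $\partial_1u'=0$ and $u=\partial_2\partial_2^*u'$. Finally, for $u\perp\ker\partial_1$ we have $\partial_2^*u=0$, and so $\|\partial_1u\|^2=\langle\Delta_1u,u\rangle$. Hence $\partial_1$ is bounded below on $(\ker\partial_1)^\perp$.
\end{proof}

In particular, for any connected finite complex with an epimorphism of its fundamental group onto $\Lambda$, the group $H_0(\,\cdot\,;V)$ is Hausdorff and isomorphic to the space $V^\Lambda$ of invariant vectors.

Let $Z$ be the connected sum of $d$ copies of $S^1\times S^2$. It contains a rose $R$ whose $k$-th petal represents $x_k$, together with disjoint spheres $S_1,\dots,S_d$ dual to the petals. Choose a link $L\subset Z$ whose $j$-th component is freely homotopic to $r_j$. By a theorem of Myers \cite{My}, every link in $Z$ is homotopic to one with hyperbolic complement. So we assume that the exterior $X$ of $L$ is hyperbolic, and by general position that $R\subset X$.

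The epimorphism $\pi_1(X)\to\pi_1(Z)\to\Lambda$ is trivial on the boundary tori. Hence each boundary torus of the cover $X_\Lambda$ projects homeomorphically to $X$. Choose a meridian $\mu_j$ and a longitude $\ell_j$ for each component of $L$. We use the letters $r_j,\mu_j,\ell_j$ also for closed lifts to $X_\Lambda$. Here $r_j$ is the lift of the relator loop in $R$ which starts at the base point, and $\mu_j,\ell_j$ lie on the torus selected by lifting the homotopy from $r_j$ to $L$.

\begin{lemma}\label{relations}
There is a matrix $Q\in M_m(\Z\Lambda)$ such that in $H_1(X_\Lambda;\Z)$
\begin{align}
[\ell_j]&=[r_j]+\sum_{h=1}^mQ_{jh}[\mu_h]&&(1\le j\le m),\label{longitude}\\
0&=\sum_{j=1}^m\overline{J_{jk}}\,[\mu_j]&&(1\le k\le d).\label{sphere}
\end{align}
The bar denotes the involution of $\Z\Lambda$ induced by $g\mapsto g^{-1}$.
\end{lemma}

\begin{proof}
The class $[\ell_j]-[r_j]$ vanishes in $H_1(Z_\Lambda;\Z)$, so it is a finite sum of translates of meridians. This gives \eqref{longitude}.

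Let $\tilde S_k$ be the lift of $S_k$ which meets the $k$-th lifted petal issuing from the base point. The intersection number of $r_j$, and hence of $\ell_j$, with $g\tilde S_k$ is the coefficient of $g$ in $J_{jk}$. It equals the intersection number of $g^{-1}\ell_j$ with $\tilde S_k$. So, up to a global sign, the right hand side of \eqref{sphere} is the boundary of $\tilde S_k\cap X_\Lambda$.
\end{proof}

\begin{proposition}\label{acyclic}
For large $n$, the Dehn filling $N$ of $X$ along the slopes $\ell_j+n\mu_j$ is hyperbolic, and
\[H_1(N;V)=H_2(N;V)=0\]
for every unitary $\Lambda$-module $V$.
\end{proposition}

\begin{proof}
The epimorphism to $\Lambda$ extends over $N$, and $N$ is hyperbolic for large $n$ by Thurston's Dehn surgery theorem \cite{T}. Let $n$ also exceed the sum of the absolute values of all coefficients of all entries of $Q$. Then $Q$ acts on $V^m$ with norm less than $n$, whatever $V$ is.

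Define $\mu,\ell:V^m\to H_1(X;V)$ by $\mu(v)=\sum v_j\otimes[\mu_j]$ and $\ell(v)=\sum v_j\otimes[\ell_j]$. The rose induces a map $s:\ker\partial_1=H_1(R;V)\to H_1(X;V)$. It surjects onto $H_1(Z;V)$, and the kernel of $H_1(X;V)\to H_1(Z;V)$ is $\im\mu$. Together with Lemma \ref{relations}, this yields
\[H_1(X;V)=\im s+\im\mu,\qquad\ell(v)=s(\partial_2v)+\mu(vQ),\qquad\mu\circ\partial_2^*=0.\]
The group $H_1(N;V)$ is the cokernel of $\ell+n\mu$.

By Lemma \ref{kazhdan}, $\partial_2$ has closed range, so $V^m=\ker\partial_2\oplus\im\partial_2^*$. Let $\Pi$ be the orthogonal projection onto the first summand. Then $\mu=\mu\circ\Pi$, and for $v\in\ker\partial_2$ we obtain
\[(\ell+n\mu)(v)=\mu\big(nv+\Pi(vQ)\big).\]
The map $v\mapsto nv+\Pi(vQ)$ is invertible on $\ker\partial_2$ by the choice of $n$. Thus the image of $\ell+n\mu$ contains $\im\mu$. Modulo $\im\mu$ it also contains $s(\im\partial_2)$, which is $\im s$ by Lemma \ref{kazhdan}. Hence $H_1(N;V)=0$.

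The first two boundary operators of $C_*(N;V)$ now have closed range, and the complex is exact in degree one. Taking adjoints gives $H^1(N;V)=0$, and Poincar\'e duality gives $H_2(N;V)=0$.
\end{proof}

\section{Mapping tori}\label{tori}

We next turn the manifold $N$ of Proposition \ref{acyclic} into a mapping torus, and then prove Theorem \ref{thm2}.

Choose a Heegaard splitting $N=U_A\cup_SU_B$ of minimal genus $g$. Let $A=\{a_1,\dots,a_g\}$ and $B$ be the boundaries of complete systems of meridian discs of the two handlebodies, in minimal position. They fill $S$. Indeed, an essential curve disjoint from both would bound a disc on each side, and a splitting of minimal genus of an irreducible manifold is irreducible.

Let $T_A,T_B$ be the products of the right Dehn twists about the components of $A$ and $B$. Then $\phi=T_AT_B^{-1}$ is pseudo-Anosov \cite{P}, and its mapping torus $M_\phi$ is hyperbolic \cite{T}. The epimorphism $\pi_1(S)\to\pi_1(N)\to\Lambda$ kills the curves of $A\cup B$, so both multitwists preserve it. It therefore extends to $\pi_1(M_\phi)$, with the stable letter mapped to the identity.

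\begin{proposition}\label{fibered}
For every unitary $\Lambda$-module $V$ we have $H_1(M_\phi;V)\cong V^\Lambda$.
\end{proposition}

\begin{proof}
Let $K_A$ and $K_B$ be the kernels of the maps from $H_1(S;V)$ to $H_1(U_A;V)$ and $H_1(U_B;V)$. By Proposition \ref{acyclic} and the Mayer--Vietoris sequence,
\[H_1(S;V)\cong H_1(U_A;V)\oplus H_1(U_B;V).\]
In particular $H_1(S;V)=K_A\oplus K_B$.

The handlebody $U_A$ retracts onto a rose dual to the discs. Let $\partial:V^g\to V$ be the boundary operator of this rose. Its range is closed by the remark after Lemma \ref{kazhdan}. The formula for the action of a Dehn twist on homology, applied in $S_\Lambda$, gives
\[T_A-1=\pm\,\alpha\circ\beta\quad\text{on }H_1(S;V).\]
Here $\beta:H_1(S;V)\to V^g$ records the intersection with the lifts of the $a_j$, and $\alpha(v)=\sum v_j\otimes[a_j]$.

The map $\beta$ is the natural map onto $H_1(U_A;V)=\ker\partial$. So it vanishes on $K_A$ and maps $K_B$ bijectively onto $\ker\partial$. The pair $(U_A,S)$ has $g$ two-cells and one three-cell, and its boundary operator is $-\partial^*$. Thus $H_2(U_A,S;V)=V^g/\im\partial^*$. Since $H_2(U_A;V)=0$, the map $\alpha$ induces a bijection of this quotient onto $K_A$. Finally, $V^g=\ker\partial\oplus\im\partial^*$.

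It follows that $T_A-1$ vanishes on $K_A$ and maps $K_B$ bijectively onto $K_A$. The same holds with $A$ and $B$ exchanged. Hence $T_A-T_B$ is bijective, and so is $\phi-1=(T_A-T_B)T_B^{-1}$. On $H_0(S;V)\cong V^\Lambda$, the map $\phi$ is the identity. The Wang sequence of the fibration now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $N_i$ and $M_i$ be the covers of $N$ and $M_\phi$ defined by $\Lambda_i$. Propositions \ref{acyclic} and \ref{fibered}, applied to $\ell^2(\Lambda_i\backslash\Lambda)$, show that $b_1(N_i)=0$ and $b_1(M_i)=1$.

Let $V$ be the direct sum of these modules, and split it as $V^\Lambda\oplus V_0$. On the first summand, the chain complex of either manifold is a finite dimensional complex tensored with $V^\Lambda$, so all ranges are closed. On the second summand $H_0=H_1=0$, so $\partial_1$ and $\partial_2$ have closed range. Parts (1) and (2) follow from Corollary \ref{gap}.

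As $\Lambda$ is infinite, $\ell^2\Lambda$ has no nonzero invariant vector. Thus $H_0(N;\ell^2\Lambda)=H_1(N;\ell^2\Lambda)=0$, and Corollary \ref{gap} gives (3) for the cover $N_\Lambda$.
\end{proof}

\section{Integral cochains}\label{cochains}

This section is independent of 3-manifolds. It establishes the isoperimetric inequality which is needed for Theorem \ref{thm3}. The \emph{weight} $|a|$ of an integral cellular chain or cochain $a$ is the number of cells on which it is nonzero. We write $\delta$ for the coboundary.

\begin{proposition}\label{small}
There are numbers $K\ge1$ and $\varepsilon>0$ such that the following holds for every connected cover $Y'\to Y$ of finite degree $n$.
\begin{enumerate}
\item For every $b\in C^0(Y';\Z)$ there is a constant $z\in\Z$ with $|b-z|\le K|\delta b|$.
\item For every $a\in C^1(Y';\Z)$ with $|a|\le\varepsilon n$ there is $b\in C^0(Y';\Z)$ with $|a-\delta b|\le K|\delta a|$.
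\end{enumerate}
\end{proposition}

For quotients of buildings, inequalities of this type are proved in \cite{KKL,EK}, and for general coefficients in \cite{DD}. We derive them from property (T) alone, by letting a section of the $\Z$-bundle defined by $a$ diffuse and then rounding it.

Let $F$ be the free group on $x_1,\dots,x_d$, and put
\[\Delta=\sum_k(2-x_k-x_k^{-1}),\qquad\mathcal P=1-\frac{\Delta}{4d}.\]
Then $\mathcal P$ is a convex combination of elements of $F$ of length at most one. For a vector $\eta$ in a unitary $F$-module, its \emph{energy} is
\[E(\eta)=\sum_k\|\eta x_k-\eta\|^2=\langle\eta\Delta,\eta\rangle.\]
We always have $E(\eta\mathcal P^t)\le E(\eta)$ for $t\in\mathbb N$. By property (T) there is $\kappa>0$ such that in every unitary $\Lambda$-module, the spectrum of $\Delta$ lies in $\{0\}\cup[\kappa,4d]$. In such a module
\begin{equation}\label{decay}
E(\eta\mathcal P^t)\le(1-\kappa/4d)^{2t}E(\eta).
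\end{equation}
The vertex set $\Omega$ of $Y'$ is a transitive right $\Lambda$-set. Hence every real function $u$ on $\Omega$, with mean $\bar u$, satisfies
\begin{equation}\label{poincare}
\kappa\|u-\bar u\|^2\le E(u).
\end{equation}

An integral 1-cochain $a$ defines an action of $F$ on $\Omega\times\Z$ by
\[(\omega,z)x_k=(\omega x_k,\,z+a(\omega,x_k)).\]
For $g\in F$, write $(\omega,z)g=(\omega g,z+a(\omega,g))$. The values of $\delta a$ are the numbers $a(\omega,r_j)$. Let $\xi\in\ell^2(\Omega\times\Z)$ be the indicator function of $\Omega\times\{0\}$. Then $E(\xi)=2|a|$.

\begin{lemma}\label{diffuse}
For every $\theta>0$ there are $t\in\mathbb N$ and $C>0$ such that for all $Y'$ and $a$,
\[E(\xi\mathcal P^t)\le\theta|a|+C|\delta a|.\]
\end{lemma}

\begin{proof}
Choose $t$ with $2(1-\kappa/4d)^{2t}<\theta$. Suppose that no $C$ works. Since $E(\xi\mathcal P^t)\le2|a|$, there is then a sequence of covers and nonzero cochains $a$ with $E(\xi\mathcal P^t)>\theta|a|$ and $|\delta a|/|a|\to0$. Consider the functions
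\[\psi_a(g)=\frac{\|\xi g-\xi\|^2}{|a|}=\frac{2\,\#\{\omega\mid a(\omega,g)\ne0\}}{|a|}\]
on $F$. They are conditionally negative definite, symmetric and subadditive, and $\sum_k\psi_a(x_k)=2$. So a subsequence converges pointwise to a function $\psi$ with the same properties.

A conjugate of $r_j^{\pm1}$ preserves each fiber $\{\omega\}\times\Z$ and acts nontrivially on at most $|\delta a|$ of them. Hence $\psi$ vanishes on the normal closure of the relators and descends to $\Lambda$. By property (T), there is a vector $\eta$ in a unitary $\Lambda$-module with $\psi(g)=\|\eta g-\eta\|^2$ \cite{BHV}. Note that $E(\eta)=2$.

If $c_g$ are finitely many real numbers with sum zero, then
\[\Big\|\sum_gc_g\,\xi g\Big\|^2=-\frac12\sum_{g,h}c_gc_h\|\xi gh^{-1}-\xi\|^2,\]
and the same identity holds for $\eta$. Applied to the coefficients of $\mathcal P^t(x_k-1)$, it shows that $E(\xi\mathcal P^t)/|a|$ converges to $E(\eta\mathcal P^t)$. So $E(\eta\mathcal P^t)\ge\theta$, which contradicts \eqref{decay}.
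\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
For (1), let $z$ be a most frequent value of $b$. Every other level set has at most $n/2$ points. By \eqref{poincare}, its size is at most $2/\kappa$ times the number of edges which leave it. Summation gives $|b-z|\le(4/\kappa)|\delta b|$.

For (2), put $C_0=4+90d/\kappa$, and let $t,C$ be given by Lemma \ref{diffuse} for $\theta=1/(2C_0)$. Choose $\varepsilon$ so small that $|a|\le\varepsilon n$ forces at least $9n/10$ vertices to be at distance more than $t$ from the support of $a$. We may assume that $a$ has minimal weight modulo coboundaries, and we have to bound $|a|$.

Let $\eta=\xi\mathcal P^t$. Each translate of $\xi$ is the indicator function of the graph of a map $\Omega\to\Z$. Therefore $\eta(\omega,\cdot)$ is a probability distribution on $\Z$ for every $\omega$. Let $u(\omega)$ be its largest mass, attained at $b(\omega)\in\Z$. The energy $E(\eta)$ is the sum over all edges of
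\[e(\omega,k)=\sum_{z\in\Z}\big(\eta(\omega x_k,z+a(\omega,x_k))-\eta(\omega,z)\big)^2.\]

Since $(u(\omega x_k)-u(\omega))^2\le e(\omega,k)$, we have $E(u)\le E(\eta)$. Moreover, $u=1$ at distance more than $t$ from the support of $a$, so $\bar u\ge9/10$. By \eqref{poincare}, at most $45E(\eta)/\kappa$ vertices have $u<3/4$. They meet at most $90dE(\eta)/\kappa$ edges.

Consider any other edge on which $a\ne\delta b$. The term $z=b(\omega)$ in $e(\omega,k)$ compares a mass at least $3/4$ with a mass at most $1/4$. So $e(\omega,k)\ge1/4$, and there are at most $4E(\eta)$ such edges. By minimality and Lemma \ref{diffuse},
\[|a|\le|a-\delta b|\le C_0E(\eta)\le\tfrac12|a|+C_0C|\delta a|.\]
Thus $|a|\le2C_0C|\delta a|$.
\end{proof}

\section{Maps to the plane}\label{plane}

We now prove Theorem \ref{thm3}. We first establish a combinatorial form of it for one auxiliary 3-manifold, and then pass to an arbitrary hyperbolic manifold by a map of degree one.

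Let $X$ be the link exterior of Section \ref{surgery}, and let $X'$ be a copy of $X$ with the opposite orientation. Glue each boundary torus of $X$ to its copy in $X'$ by the involution which acts as $-1$ on first homology. The result is a closed connected oriented 3-manifold $W$.

The boundary tori of $X_\Lambda$ project homeomorphically to $X$. So we can glue each of them to its copy in $X'_\Lambda$ by the same involution. This gives a connected regular cover $W_\Lambda\to W$ with deck group $\Lambda$. Put $W_i=\Lambda_i\backslash W_\Lambda$ and $Y_i=\Lambda_i\backslash\tilde Y$.

\begin{lemma}\label{chainmap}
For any finite cell structure on $W$, there is a $\Lambda$-equivariant chain map $\Phi:C_*(\tilde Y;\Z)\to C_*(W_\Lambda;\Z)$ which is multiplication by $2$ on $H_0=\Z$.
\end{lemma}

\begin{proof}
The cellular chain complexes of different cell structures are equivariantly homotopy equivalent. So we may assume that the rose $R$ and its copy $R'\subset X'$ are subcomplexes.

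The 1-skeleton of $\tilde Y$ is identified with the preimage of $R$, and also with that of $R'$. Map each vertex and each edge to the sum of its two copies. The boundary of the $j$-th two-cell is then mapped to $r_j+r_j'$. By \eqref{longitude}, $r_j$ is homologous in $X_\Lambda$ to a cycle on the boundary, and $r'_j$ is homologous in $X'_\Lambda$ to the copy of this cycle. The gluing makes these two boundary classes negatives of each other. Hence $r_j+r_j'$ bounds an integral 2-chain in $W_\Lambda$. Take it as the image of the two-cell, and extend equivariantly.
\end{proof}

\begin{definition}
A \emph{sweepout} of a closed oriented triangulated 3-manifold $M$ consists of a triangulation $\mathcal T$ of $S^2$ and homomorphisms
\[z:C_j(\mathcal T;\Z)\to C_{j+1}(M;\Z)\qquad(j=0,1,2)\]
such that $\partial z=z\partial$, such that $z[S^2]=\pm[M]$, and such that $z(v_0)=0$ for some vertex $v_0$. Its \emph{weight} is the maximum of $|z(\tau)|$ over the simplices $\tau$ of $\mathcal T$.
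\end{definition}

Fix a triangulation of $W$ and lift it to the covers.

\begin{proposition}\label{sweep}
There is $c_1>0$ such that every sweepout of $W_i$ has weight at least $c_1n_i$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{chainmap} to the dual cell structure of the triangulation. The map $\Phi$ descends to $Y_i$ and $W_i$. For a simplicial $(3-k)$-chain $y$ in $W_i$, define a $k$-cochain on $Y_i$ by the intersection numbers
\[\Psi(y)(\sigma)=y\cdot\Phi(\sigma).\]
After changing the sign of $\Psi$ in some degrees, we have $\delta\Psi=\Psi\partial$. The cochain $\Psi[W_i]$ is the constant $\pm2$. Since $\Phi$ is determined by finitely many finite chains, $|\Psi(y)|\le C|y|$ with $C$ independent of $i$.

Given a sweepout $z$, put $c=\Psi\circ z$. Then $c(\tau)\in C^{2-j}(Y_i;\Z)$ for each $j$-simplex $\tau$, and $\delta c(\tau)=c(\partial\tau)$ for $j=1,2$. Let $w$ be the largest of the weights $|c(\tau)|$. It suffices to derive a contradiction from
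\[(2K+1)w\le\varepsilon n_i\qquad\text{and}\qquad\big(1+3K(2K+1)\big)w<n_i,\]
where $K,\varepsilon$ are as in Proposition \ref{small}.

We first find for each vertex $v$ a 1-cochain $a(v)$ with $\delta a(v)=c(v)$ and $|a(v)|\le Kw$. Put $a(v_0)=0$ and proceed along a spanning tree of $\mathcal T$. If $a(v)$ is defined and $e$ is an edge from $v$ to $v'$, then $a(v)+c(e)$ has coboundary $c(v')$ and weight at most $(K+1)w$. By Proposition \ref{small}(2), we can change it by a coboundary to obtain $a(v')$.

Extend $a$ linearly. For every edge $e$, the cochain $c(e)-a(\partial e)$ is a cocycle of weight at most $(2K+1)w$. By Proposition \ref{small}(2) it is a coboundary. By part (1) it equals $\delta b(e)$ for a 0-cochain with $|b(e)|\le K(2K+1)w$. Extend $b$ linearly as well.

For every triangle $\tau$, the 0-cochain $c(\tau)-b(\partial\tau)$ is a cocycle, hence constant. Its weight is less than the number $n_i$ of vertices of $Y_i$, so it vanishes. Summing over the triangles gives
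\[\pm2=c[S^2]=b(\partial[S^2])=0,\]
a contradiction.
\end{proof}

We use two further results. The first is the virtual domination theorem of Liu and Sun \cite{LS}.

\begin{theorem}\label{domination}
For every closed oriented hyperbolic 3-manifold and every closed oriented 3-manifold $W$, some finite cover of the former admits a $\pi_1$-surjective map of degree one to $W$.
\end{theorem}

The second is the deformation theorem of Federer and Fleming \cite{FF}, in the form of \cite[Theorem 10.3.3]{Ep}. Its constant depends only on the geometry of the simplices, so it is the same in all covers.

\begin{theorem}\label{deformation}
Let $M$ be a closed Riemannian manifold with a smooth triangulation. There is $C>0$ with the following property. Let $T$ be an integral Lipschitz chain in a finite cover of $M$ whose boundary is simplicial. Then $T=P+\partial U$ as currents, where $P$ is an integral simplicial chain and $U$ is an integral Lipschitz chain, both of mass at most $C$ times the mass of $T$.
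\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Theorem \ref{domination}, the given manifold has a finite cover $M$ with a $\pi_1$-surjective map $h:M\to W$ of degree one. Choose a smooth triangulation of $M$ with simplices of diameter at most one, fine enough that $h$ can be taken simplicial. Pulling back the covers $W_i$ gives a tower $(M_i)$ with $\vol(M_i)=n_i\vol(M)$ and simplicial maps $M_i\to W_i$ of degree one. These maps take sweepouts to sweepouts and do not increase the weight. By Proposition \ref{sweep},
\begin{equation}\label{weight}
\text{every sweepout of $M_i$ has weight at least $c_1n_i$.}
\end{equation}

Let $f:M_i\to\R^2\subset S^2$ be piecewise linear. Choose a triangulation $\mathcal T$ of $S^2$ which has $v_0=\infty$ as a vertex, and which near the image of $f$ is linear, in general position with respect to $f$, and as fine as we please. The preimage of a $j$-simplex $\tau$ is a polyhedral $(j+1)$-chain $p(\tau)$. With suitable orientations,
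\[\partial p=p\partial,\qquad p[S^2]=\pm[M_i],\qquad p(v_0)=0.\]
It remains to make $p$ simplicial for the lifted triangulation, with control of the weight.

\smallskip\noindent\emph{Part (1).}
Let $f_0:M_i\to\R^2$ be continuous, and let $q$ be the largest number of closed tetrahedra met by a fiber. The images of the tetrahedra are compact. So each point $y\in\R^2$ has a neighborhood $O_y$ whose preimage meets only the tetrahedra met by $f_0^{-1}(y)$.

Approximate $f_0$ by a map $f$ which is linear on a subdivision of the triangulation. If $f$ is close to $f_0$ and $\mathcal T$ is fine, then by the Lebesgue number lemma each $p(\tau)$ is supported in some $f_0^{-1}(O_y)$. Subdivide further so that all $p(\tau)$ are simplicial, and apply a simplicial approximation of the identity from this subdivision to the original triangulation. It maps each simplex into its carrier. We obtain a sweepout in which each chain is supported in the union of at most $q$ closed tetrahedra. Its weight is at most $6q$.

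By \eqref{weight}, some fiber of $f_0$ meets at least $c_1n_i/6$ tetrahedra. They lie in its $1$-neighborhood, and their volumes are bounded below independently of $i$.

\smallskip\noindent\emph{Part (2).}
Let $l$ be the supremum of the lengths of the fibers of the given piecewise linear map $f$. We may assume $l<\infty$. Then $f$ has rank two on every tetrahedron of a triangulation on which it is linear. In particular $l>0$, and the masses of $p(\tau)$ for edges and triangles tend to zero uniformly with the mesh of $\mathcal T$. So we may assume that all $p(\tau)$ have mass at most $l$.

Apply Theorem \ref{deformation} first to the vertices and then to the edges, writing
\[p(v)=z(v)+\partial U(v),\qquad p(e)-U(\partial e)=z(e)+\partial U(e),\]
with $z(v_0)=0$ and $U(v_0)=0$. The second application is legitimate since $p(e)-U(\partial e)$ has the simplicial boundary $z(\partial e)$. For a triangle $\tau$, put
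\[z(\tau)=p(\tau)-U(\partial\tau).\]
This 3-chain has the simplicial boundary $z(\partial\tau)$. Its multiplicity is therefore constant on each tetrahedron, so it is simplicial. Moreover $z[S^2]=p[S^2]$.

Thus $z$ is a sweepout. The masses of its chains, and hence their weights, are at most $C'l$ with $C'$ independent of $i$ and $f$. By \eqref{weight} we have $l\ge c_1n_i/C'$, which completes the proof.
\end{proof}

\begin{remark}
Let $\omega$ be any positive function which tends to infinity. Alternate between passing to a cover of large injectivity radius and moving far up a tower provided by Theorem \ref{thm3}. This gives a tower whose injectivity radius tends to infinity, and in which Theorem \ref{thm3} holds with $c$ replaced by $1/\omega(\vol(M_i))$. In the same way, Theorem \ref{thm1} gives such a tower with $\lambda(M_i)\ge1/\omega(\vol(M_i))$. For $\lambda$ this cannot be improved to a positive constant, as noted in the introduction. For the waist we do not know whether it can.
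\end{remark}

\end{document}
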